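\documentclass[a4paper,11pt,fleqn]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label={\rm(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\RR}{\mathbb R}
\newcommand{\scal}[2]{\langle #1\mid #2\rangle}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{\sffamily Nested Warped Proximal Iterations for\\
Monotone Inclusions on Hadamard Manifolds}
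\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bfseries Abstract.}
In $\RR^N$, the ellipsoid method solves convex minimization problems and
monotone inclusions to accuracy $\eps$ in time polynomial in $N$ and
$\log(1/\eps)$. Its extension to curved spaces was posed as an open problem by
Criscitiello, Mart\'inez-Rubio, and Boumal, who treated constant curvature.
We show that, on every Hadamard manifold with curvature bounded below, these
problems can be solved deterministically in time
$(N\log(1/\eps))^{O(\log\log(1/\eps))}$, up to a polynomial factor in the
curvature-scaled radius of the domain. On the powers of a fixed symmetric
space, polynomial time is achieved. The method rests on warped resolvents that
produce cuts deep enough to remain valid in a flat chart, and that are
themselves evaluated recursively on smaller balls.

\section{Introduction}

Let $\XX$ be a Hadamard manifold of dimension $N$, for instance the positive
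definite matrices with the affine-invariant metric. Geodesically convex
minimization problems and fixed point problems for nonexpansive operators on
$\XX$ amount to finding a zero of a monotone vector field $M$
\cite{Li09,Neme99}. Each evaluation $u\in Mx$ confines the zeros to the set
\begin{equation}\label{e:cut}
\{z\in\XX\mid\scal{u}{\log_xz}\leq0\}.
\end{equation}
If $\XX=\RR^N$, this set is a half-space, and the ellipsoid method reaches
accuracy $\eps$ in time polynomial in $N$ and $\log(1/\eps)$
\cite{Grot88,Nemi10}. On a general manifold, the sets \eqref{e:cut} are not
convex and no chart turns them all into half-spaces.

Criscitiello, Mart\'inez-Rubio, and Boumal \cite{Cris23} asked whether a
Lipschitzian geodesically convex function can nonetheless be minimized
deterministically with $\operatorname{poly}(N)\log(1/\eps)$ subgradients and
$\operatorname{poly}(N)$ operations per subgradient. In constant curvature,
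where geodesics can be straightened, they gave a method using
$O(N^2\log^2(1/\eps))$ subgradients on a ball of fixed radius. On general
Hadamard manifolds, subgradient methods take time polynomial in $1/\eps$
\cite{Zhan16}. Rusciano \cite{Rusc19} showed that $O(N^2\log(1/\eps))$
subgradients suffice, but his queries are centerpoints, for which no efficient
construction is known. Interior point methods \cite{Hira23} require a
self-concordant barrier and do not apply to a black-box function. To our
knowledge, no method for general Hadamard manifolds has a running time that is
subexponential in both $N$ and $\log(1/\eps)$. We obtain one by adapting the
warped resolvents of B\`ui and Combettes \cite{Bui20}.

\begin{definition}[Warped resolvent]\label{d:1}
Let $M$ be a set-valued vector field on $\XX$ and let $K=(K_x)_{x\in\XX}$ be a
family of single-valued vector fields such that $K_xx=0$ for every $x$. If
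$K_x+M$ has exactly one zero, this zero is denoted by $J_M^Kx$. We call
$J_M^K$ the warped resolvent of $M$ with kernel $K$.
\end{definition}

In a Euclidean space, the choice $K_x=F-Fx$ gives the operator
$(F+M)^{-1}\circ F$ of \cite{Bui20}. The principle of that paper is to tailor
the kernel to the problem, use the warped resolvent to produce a point in the
graph of $M$, and derive from this point a half-space containing the zeros (see
also \cite{Gise21} and, for standard resolvents, \cite{Solo99}). There the
kernel serves to split $M$. Here it serves to prescribe the \emph{depth} of the
cut.

Normal coordinates on a ball of radius $R$ distort squared distances by
$O(R^4)$, which can ruin the cut \eqref{e:cut}. We use a kernel for which
$J_M^Kx$ lies within $\rho$ of $x$ and either solves the problem or lowers the
squared distance to the solution by a fixed multiple of $\rho^2$, however small
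$M$ is. For $\rho=R^{3/2}$ this gain exceeds the distortion, so the Euclidean
ellipsoid method can be run in the chart. Moreover, evaluating $J_M^Kx$ is a
problem of the original type on a ball of radius $\rho$. The radii thus
decrease doubly exponentially, and after $O(\log\log(1/\eps))$ levels the
curvature is negligible.

The resulting complexity is quasi-polynomial (Theorem~\ref{t:1}). For example,
it is $N^{O(\log N)}$ on a ball of fixed radius when $\log(1/\eps)$ is
polynomial in $N$. It requires only a lower curvature bound, and it covers
monotone inclusions as well as minimization. On powers of a fixed symmetric
space, which arise in manifold-valued imaging \cite{Wein14}, we obtain a bound
polynomial in $N$ and $\log(1/\eps)$ (Theorem~\ref{t:2}). We do not obtain a
polynomial bound on general manifolds, so the question of \cite{Cris23} in its
literal form is not settled here.

Section~\ref{sec:2} collects notation and preliminary facts. The kernel is
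constructed and studied in Section~\ref{sec:3}. The algorithms are analyzed in
Section~\ref{sec:4}, and Section~\ref{sec:5} applies them to inclusion,
minimization, and fixed point problems.

\section{Notation and background}\label{sec:2}

Throughout, $\XX$ is a complete simply connected Riemannian manifold of
dimension $N\geq2$ with sectional curvatures in $[-\kappa,0]$. Its distance is
$d$, the scalar product and norm of $T_x\XX$ are $\scal{\cdot}{\cdot}$ and
$\|\cdot\|$, and $\log_x$ is the inverse of the diffeomorphism
$\exp_x\colon T_x\XX\to\XX$. The closed ball with center $x$ and radius $\rho$
is $B(x;\rho)$. Convexity on $\XX$ is understood along geodesics. If $C$ is a
nonempty closed convex set, its distance function $d_C$ is convex and its
projection operator $\proj_C$ is nonexpansive \cite{Baca14}.

A set-valued vector field $M$ is \emph{regular} if its values
$Mx\subset T_x\XX$ are nonempty and convex, its graph is closed, and it is
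locally bounded. It is bounded by $\beta$ on a set $S$ if $\|u\|\leq\beta$
whenever $x\in S$ and $u\in Mx$. It is $\mu$-strongly monotone, with $\mu>0$,
if
\begin{equation}\label{e:mono}
(\forall x,y\in\XX)(\forall u\in Mx)(\forall v\in My)\quad
\scal{u}{\log_xy}+\scal{v}{\log_yx}\leq-\mu\,d(x,y)^2,
\end{equation}
and monotone if this holds with $\mu=0$. The subdifferential of a real-valued
convex function is regular and monotone \cite{Li09}.

An \emph{evaluation} of $M$ at $x$ returns an arbitrary element of $Mx$. An
\emph{operation} is an exact real arithmetic operation, comparison, or square
root, or the computation of an exponential, a logarithm, a scalar product, or
an orthonormal basis of a tangent space.

\begin{lemma}\label{l:geo}
Let $o\in\XX$, and let $\xi$ and $\eta$ be in $T_o\XX$. Then the following
hold:
\begin{enumerate}
\item\label{l:geoi} $\|\xi-\eta\|\leq d(\exp_o\xi,\exp_o\eta)$.
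\item\label{l:geoii} Suppose that $\kappa\leq1$ and
$\max\{\|\xi\|,\|\eta\|\}\leq R\leq1$. Then
\[
d(\exp_o\xi,\exp_o\eta)^2\leq(1+R^2)\|\xi-\eta\|^2\leq\|\xi-\eta\|^2+4R^4.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Rauch's comparison theorem \cite[Chapter~1]{Chee75}, the singular values of
the differential of $\exp_o$ are at least $1$. If $\kappa\leq1$, they are at
most $(\sinh R)/R$ on $B(0;R)$. Integrate along the geodesic joining
$\exp_o\xi$ and $\exp_o\eta$ for \ref{l:geoi}. For \ref{l:geoii}, integrate
along $[\xi,\eta]$ and use $(\sinh R)^2/R^2\leq1+R^2$.
\end{proof}

In particular,
\begin{equation}\label{e:cos}
(\forall x,y,z\in\XX)\quad
d(x,z)^2\geq d(x,y)^2+d(y,z)^2-2\scal{\log_yx}{\log_yz}.
\end{equation}
Adding \eqref{e:cos} to the inequality obtained by exchanging $y$ and $z$ shows
that $y\mapsto-\log_yx$ is $1$-strongly monotone.

\begin{lemma}\label{l:zero}
Let $M$ be a regular vector field. Then the following hold:
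\begin{enumerate}
\item\label{l:zeroi} Let $x\in\XX$ and $\rho>0$. Suppose that
$\scal{u}{\log_yx}\leq0$ whenever $d(x,y)=\rho$ and $u\in My$. Then $M$ has a
zero in $B(x;\rho)$.
\item\label{l:zeroii} If $M$ is strongly monotone, it has exactly one zero.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{l:zeroi}: Set $S=B(0;\rho)\subset T_x\XX$ and
$F\colon\xi\mapsto(\mathrm D\exp_x)_\xi^*M(\exp_x\xi)$. Since
$(\mathrm D\exp_x)_\xi\xi=-\log_{\exp_x\xi}x$, we have $\scal{w}{\xi}\geq0$
whenever $\|\xi\|=\rho$ and $w\in F\xi$. Apply Kakutani's theorem to
$(\xi,w)\mapsto\{\proj_S(\xi-w)\}\times F\xi$ on the product of $S$ and a ball
containing $F(S)$. We obtain $\xi\in S$ and $w\in F\xi$ such that $w=-t\xi$,
where $t\geq0$, and $t=0$ unless $\|\xi\|=\rho$. Hence $w=0$ and
$0\in M(\exp_x\xi)$.

\ref{l:zeroii}: Fix $x$ and $v\in Mx$. By \eqref{e:mono}, the hypothesis of
\ref{l:zeroi} holds for $\rho>\|v\|/\mu$. Uniqueness also follows from
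\eqref{e:mono}.
\end{proof}

We use the ellipsoid method in the following form.

\begin{lemma}\label{l:ell}
Let $D\geq2$, let $0<s<R$, and set $n=\lceil2D(D+1)\ln(R/s)\rceil$. There is a
deterministic procedure that proposes at most $n$ points
$\xi_t\in B(0;R)\subset\RR^D$, receives a vector $w_t\in\RR^D$ after each
proposal, uses $O(nD^2)$ operations, and has the following property. Every ball
of radius $s$ contained in $B(0;R)$ contains a point $\eta$ such that
$\scal{w_t}{\eta-\xi_t}\geq0$ for some $t$.
\end{lemma}
\begin{proof}
Run $n$ steps of the central-cut ellipsoid method from $B(0;R)$. A center
outside $B(0;R)$ is cut off by the half-space whose outer normal is that
center, and it is not proposed. If some $w_t$ is zero, stop, as the property
then holds. Each step multiplies the volume by less than $\exp(-1/(2D+2))$
\cite[Chapter~3]{Grot88}. A ball violating the property would lie in the last
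ellipsoid, whose volume is too small.
\end{proof}

A run of the ellipsoid method does not reveal which of its centers is close to
the solution. The next lemma extracts such a point. It plays the role of the
accuracy certificates of \cite{Nemi10}.

\begin{lemma}\label{l:loc}
Let $D\geq2$, let $P$ be a linear operator from $\RR^D$ to a Euclidean space,
and let $R,\sigma,G,e$ be strictly positive, with $e\leq GR/2$. Let
$\overline\theta\in B(0;R)\subset\RR^D$ be unknown. Suppose that, given
$\theta\in B(0;2R)$, a routine returns a function $\varphi$ such that
\begin{equation}\label{e:loc}
\varphi-\sigma\|P\cdot\|^2\ \text{is affine},\quad
\varphi\ \text{is $G$-Lipschitzian on}\ B(0;2R),\quad
\varphi(\theta)\geq-e,\quad\varphi(\overline\theta)\leq e.
\end{equation}
Set $n=\lceil2D(D+1)\ln(2RG/e)\rceil$. Then at most $n$ calls to the routine
yield $\widehat\theta\in B(0;2R)$ such that
$\|P\widehat\theta-P\overline\theta\|^2\leq14e/\sigma$. If $P$ and $P^*$ can be
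applied in $O(D)$ operations, the additional work is $O(n^2D)$ operations.
\end{lemma}
\begin{proof}
Set $s=e/G\leq R/2$ and apply Lemma~\ref{l:ell} in $B(0;2R)$. Answer each
proposal $\theta_t$ by $\nabla\varphi_t(\theta_t)$, where $\varphi_t$ is
returned by the routine at $\theta_t$. Set $\Phi=\max_t\varphi_t$ and let
$\theta\in B(0;3R/2)$. There are $t$ and $\eta\in B(\theta;s)$ such that, by
convexity, $\varphi_t(\eta)\geq\varphi_t(\theta_t)\geq-e$. Hence
$\Phi(\theta)\geq-2e$.

Now apply Lemma~\ref{l:ell} again, answering with subgradients of the known
function $\Phi$. Let $\widehat\theta$ be a proposal with the smallest value of
$\Phi$. For some $\eta\in B(\overline\theta;s)$, we have
$\Phi(\widehat\theta)\leq\Phi(\eta)\leq\Phi(\overline\theta)+e\leq2e$. The
midpoint of $\widehat\theta$ and $\overline\theta$ lies in $B(0;3R/2)$, and
$\Phi-\sigma\|P\cdot\|^2$ is convex. Therefore
$-2e\leq3e/2-(\sigma/4)\|P\widehat\theta-P\overline\theta\|^2$.
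\end{proof}

\section{Warped resolvents on Hadamard manifolds}\label{sec:3}

\begin{example}
Let $\gamma>0$ and set $K_x\colon y\mapsto-\gamma^{-1}\log_yx$. Then $J_M^K$ is
the usual resolvent of $\gamma M$ \cite{Li09}. Its displacement equals
$\gamma\|u\|$ for some $u\in M(J_M^Kx)$, and thus depends on the local size of
$M$.
\end{example}

The next kernel removes this dependence. It is a continuous substitute for the
normal cone to a ball, and is thereby related to the ball optimization oracles
of \cite{Carm20}.

\begin{example}\label{ex:K}
Let $\rho>0$ and $\beta>0$, and set
$\psi\colon t\mapsto\min\{1,\max\{0,2t/\rho-1\}\}$. The kernel
$K=K[\rho,\beta]$ is defined by $K_xx=0$ and
\begin{equation}
(\forall y\neq x)\quad K_xy=-\beta\,\psi\big(d(x,y)\big)\frac{\log_yx}{d(x,y)}.
\end{equation}
The field $K_x$ is the gradient of the convex function
$y\mapsto\beta\int_0^{d(x,y)}\psi$. It is monotone, continuous, and bounded by
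$\beta$ on $\XX$, and it vanishes on $B(x;\rho/2)$.
\end{example}

\begin{proposition}\label{p:1}
Let $M$ be regular and $\mu$-strongly monotone with zero $z$, let $x\in\XX$,
and suppose that $M$ is bounded by $\beta$ on $B(x;\rho)$. Set
$K=K[\rho,\beta]$. Then the following hold:
\begin{enumerate}
\item\label{p:1i} $K_x+M$ is regular and $\mu$-strongly monotone, $p=J_M^Kx$ is
well defined, and $d(x,p)\leq\rho$.
\item\label{p:1ii} $d(p,z)^2\leq d(x,z)^2-d(x,p)^2$.
\item\label{p:1iii} If $d(x,p)\leq\rho/2$, then $p=z$.
\end{enumerate}
\end{proposition}
\begin{proof}
\ref{p:1i}: The first claim follows from Example~\ref{ex:K}. If $d(x,y)=\rho$
and $u\in My$, then $\scal{K_xy+u}{\log_yx}\leq-\beta\rho+\beta\rho=0$. Apply
Lemma~\ref{l:zero}.

\ref{p:1ii}: We have $t\log_px=-K_xp\in Mp$ for some $t\geq0$. If $t=0$, then
$p=z$. If $t>0$, then \eqref{e:mono} gives $\scal{\log_px}{\log_pz}\leq0$. In
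both cases the claim follows from \eqref{e:cos}.

\ref{p:1iii}: Here $K_xp=0$, so $0\in Mp$.
\end{proof}

These properties persist under inexact evaluation.

\begin{proposition}\label{p:2}
In the setting of Proposition~\ref{p:1}, let $0<\delta\leq\rho/12$ and let
$q\in B(J_M^Kx;\delta)$. Then the following hold:
\begin{enumerate}
\item\label{p:2i} If $d(x,q)\leq\rho/3$, then $d(q,z)\leq\delta$.
\item\label{p:2ii} If $d(x,q)>\rho/3$, then
$d(q,z)^2\leq d(x,z)^2-\rho^2/16+3\delta\,d(x,z)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Set $p=J_M^Kx$.

\ref{p:2i}: Since $d(x,p)\leq\rho/2$, Proposition~\ref{p:1}\ref{p:1iii} gives
$p=z$.

\ref{p:2ii}: We have $d(x,p)\geq\rho/4\geq\delta$. By
Proposition~\ref{p:1}\ref{p:1ii}, $d(p,z)^2\leq d(x,z)^2-\rho^2/16$, and both
$d(p,z)$ and $\delta$ are at most $d(x,z)$. It remains to expand
$d(q,z)^2\leq(d(p,z)+\delta)^2$.
\end{proof}

\section{Nested warped proximal iterations}\label{sec:4}

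We first treat the strongly monotone case. The modulus will enter the bounds
only through its logarithm, so that the general case follows by regularization
in Section~\ref{sec:5}.

\begin{problem}\label{pb}
We are given $x_0\in\XX$, strictly positive numbers $r,\beta,\mu$, and
$\eps\in\left]0,1\right]$. The field $M$ is regular, $\mu$-strongly monotone,
and bounded by $\beta$ on $B(x_0;3r)$, and its zero $z$ lies in $B(x_0;r)$. The
task is to find $x\in\XX$ such that $d(x,z)\leq\eps r$. We set
\begin{equation}\label{e:par}
\zeta=\max\{1,r\sqrt\kappa\}\quad\text{and}\quad
\Lambda=34+\log_2\frac{\zeta\beta}{\mu r\eps}.
\end{equation}
\end{problem}

Applying \eqref{e:mono} to $z$ and a point at distance $r$ from $z$ shows that
$\mu r\leq\beta$. In particular, $\Lambda\geq34$. Our first principle reduces
Problem~\ref{pb} to the evaluation of warped resolvents. A similar passage to
small balls is used in \cite{Cris23}.

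\begin{proposition}\label{p:out}
In Problem~\ref{pb}, let $0<\rho\leq r$, let $0<\delta\leq\eps\rho^2/(96r)$,
and set $K=K[\rho,\beta]$. Iterate
\begin{equation}\label{e:out}
\begin{array}{l}
\text{for}\;n=0,1,\ldots\\
\left\lfloor\begin{array}{l}
\text{find}\;x_{n+1}\in B(J_M^Kx_n;\delta)\\
\text{if}\;d(x_n,x_{n+1})\leq\rho/3,\;\text{return}\;x_{n+1}.
\end{array}\right.
\end{array}
\end{equation}
Then $J_M^K$ is applied only at points of $B(x_0;2r)$, and a solution to
Problem~\ref{pb} is returned after at most $32r^2/\rho^2+1$ iterations.
\end{proposition}
\begin{proof}
Suppose that $d(x_n,z)\leq r$, as is the case for $n=0$. Then
$x_n\in B(x_0;2r)$ and $B(x_n;\rho)\subset B(x_0;3r)$, so
Proposition~\ref{p:2} applies. If the algorithm stops, then
$d(x_{n+1},z)\leq\delta\leq\eps r$. Otherwise,
$d(x_{n+1},z)^2\leq d(x_n,z)^2-\rho^2/32$. The claims follow by induction.
\end{proof}

The second principle is the core of the method. It finds a zero in a ball of
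radius $R$ by means of warped resolvents at radius $R^{3/2}$, with no loss of
accuracy.

\begin{proposition}\label{p:step}
Suppose that $\kappa\leq1$. Let $0<R\leq2^{-12}$ and
$0<\delta\leq2^{-10}R^2$, and let $o\in\XX$. Let $A$ be regular, $\mu$-strongly
monotone, and bounded by $b$ on $B(o;4R)$, with zero $z\in B(o;R)$. Set
$\rho=R^{3/2}$ and $K=K[\rho,b]$. Run the procedure of Lemma~\ref{l:ell} in
$B(0;2R)\subset T_o\XX$ with $s=\rho/256$, as follows:
\begin{equation}\label{e:step}
\begin{array}{l}
\text{for each proposal}\;\xi_t\\
\left\lfloor\begin{array}{l}
c_t=\exp_o\xi_t\\
\text{find}\;q_t\in B(J_A^Kc_t;\delta)\\
\text{if}\;d(c_t,q_t)\leq\rho/3,\;\text{return}\;q_t\\
\text{else answer}\;w_t=\xi_t-\log_oq_t.
\end{array}\right.
\end{array}
\end{equation}
Then a point is returned before the procedure ends, and it lies in
$B(z;\delta)$.
\end{proposition}
\begin{proof}
We have $B(c_t;\rho)\subset B(o;4R)$ and $\delta\leq\rho/12$, so
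Proposition~\ref{p:2} applies. In particular, a returned point lies in
$B(z;\delta)$. Suppose that no point is returned, and set
$\overline\xi=\log_oz$. Fix $t$. Both $d(c_t,z)$ and $\|\xi_t-\overline\xi\|$
are at most $3R$. Hence Lemma~\ref{l:geo}\ref{l:geoi},
Proposition~\ref{p:2}\ref{p:2ii}, and Lemma~\ref{l:geo}\ref{l:geoii} with
radius $2R$ give
\begin{align}
\|\xi_t-w_t-\overline\xi\|^2
&\leq d(q_t,z)^2\nonumber\\
&\leq d(c_t,z)^2-\rho^2/16+9\delta R\nonumber\\
&\leq\|\xi_t-\overline\xi\|^2+36R^4-\rho^2/16+9\delta R\nonumber\\
&\leq\|\xi_t-\overline\xi\|^2-\rho^2/32.
\end{align}
The last step holds because $36R^4$ and $9\delta R$ are both at most
$R^3/64=\rho^2/64$. Expanding the left-hand side yields
$\scal{w_t}{\overline\xi-\xi_t}\leq-\rho^2/64$. Moreover,
$\|w_t\|\leq d(c_t,q_t)\leq\rho+\delta\leq2\rho$. Therefore
\begin{equation}
\big(\forall\eta\in B(\overline\xi;s)\big)\quad
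\scal{w_t}{\eta-\xi_t}\leq-\rho^2/64+2\rho s<0.
\end{equation}
This holds for every $t$, and $B(\overline\xi;s)\subset B(0;2R)$, which
contradicts Lemma~\ref{l:ell}.
\end{proof}

On a sufficiently small ball, direct evaluations of the field are enough.

\begin{proposition}\label{p:base}
Suppose that $\kappa\leq1$. Let $0<\rho\leq2^{-12}$ and $0<\mu\leq b$, and let
$o\in\XX$. Let $A$ be regular, $\mu$-strongly monotone, and bounded by $b$ on
$B(o;2\rho)$, with zero $z\in B(o;\rho)$. Set
$n=\lceil2N(N+1)\ln\rho^{-2}\rceil$. Then a point $x$ such that
$d(x,z)^2\leq2^{13}\rho^3b/\mu$ can be found with at most $n$ evaluations of
$A$ and $O(n^2N)$ operations.
\end{proposition}
\begin{proof}
Set $\lambda=\rho/b$, $\sigma=\lambda\mu\leq\rho$, and $\overline\xi=\log_oz$.
Given $\xi\in B(0;2\rho)\subset T_o\XX$, compute
\begin{equation}
y=\exp_o\xi,\quad u\in Ay,\quad y'=\exp_y(-\lambda u),\quad
w=\xi-\log_oy',
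\end{equation}
and define $\varphi\colon\eta\mapsto\scal{w}{\eta-\xi}+\sigma\|\eta-\xi\|^2$.
We have $\varphi(\xi)=0$ and $\|w\|\leq d(y,y')\leq\rho$. Thus $\varphi$ is
$2\rho$-Lipschitzian on $B(0;2\rho)$.

The points $y$, $y'$, and $z$ lie in $B(o;3\rho)\cap B(y;3\rho)$. By
\eqref{e:mono} and Lemma~\ref{l:geo}\ref{l:geoi},
$\scal{u}{\log_yz}\leq-\mu\|\xi-\overline\xi\|^2$. We now apply
Lemma~\ref{l:geo}\ref{l:geoii} with radius $3\rho$, once at $y$ and twice at
$o$:
\begin{align}
\|\xi-w-\overline\xi\|^2
&\leq d(y',z)^2\nonumber\\
&\leq\|\lambda u+\log_yz\|^2+324\rho^4\nonumber\\
&=d(y,y')^2+2\lambda\scal{u}{\log_yz}+d(y,z)^2+324\rho^4\nonumber\\
&\leq\|w\|^2+(1-2\sigma)\|\xi-\overline\xi\|^2+972\rho^4.
\end{align}
Expanding the left-hand side gives $\varphi(\overline\xi)\leq486\rho^4$. Hence
Lemma~\ref{l:loc} applies with $P=\operatorname{Id}$, $R=\rho$, $G=2\rho$, and
$e=486\rho^4$, for which $2RG/e\leq\rho^{-2}$. It yields
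$\widehat\xi\in B(0;2\rho)$ such that
$\|\widehat\xi-\overline\xi\|^2\leq6804\rho^3b/\mu$. By
Lemma~\ref{l:geo}\ref{l:geoii}, $x=\exp_o\widehat\xi$ has the desired property.
\end{proof}

We can now nest these constructions.

\begin{theorem}\label{t:1}
Problem~\ref{pb} can be solved by a deterministic algorithm that uses at most
\begin{equation}\label{e:Q}
Q=2^{30}\,\zeta^2\,\big(26N^2\Lambda\big)^{2\log_2\Lambda}
\end{equation}
evaluations of $M$ and $O(N^3\Lambda Q)$ operations, and that stores a number
of reals polynomial in $N$ and $\Lambda$.
\end{theorem}
\begin{proof}
Multiply all lengths by $\zeta/r$. This leaves $\mu$ and $\beta/r$ unchanged,
so we may assume that $\kappa\leq1$ and $r=\zeta\geq1$. Then $\mu\leq\beta$ and
$2^{-\Lambda}=2^{-34}\mu\eps/\beta$. Let $L$ be the smallest integer such that
$(3/2)^L\geq\Lambda/3$, and set
\begin{equation}
(\forall k\in\{0,\ldots,L\})\quad\rho_k=2^{-12(3/2)^k},\quad
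\beta_k=2^{k+1}\beta,\qquad\text{and}\qquad
\delta=2^{-10}\rho_{L-1}^2=2^{-10}\rho_L^{4/3}.
\end{equation}
Since $L\leq(3/2)^L<\Lambda/2$, we have $4(3/2)^L\geq\Lambda+L$ and
\begin{equation}\label{e:est}
\rho_L^{1/3}\leq2^{-34-L}\frac{\mu\eps}{\beta},\qquad
\rho_L^{-2}\leq2^{12\Lambda},\qquad
L+1\leq\log_{3/2}\Lambda\leq2\log_2\Lambda.
\end{equation}
Set $n=26N^2\Lambda$ and note that
$\lceil2N(N+1)\ln\rho_L^{-2}\rceil\leq n$.

Call $(o,A)$ an \emph{instance of level $k$} if $A$ is regular, $\mu$-strongly
monotone, and bounded by $\beta_k$ on $B(o;4\rho_k)$, and if its zero lies in
$B(o;\rho_k)$. We show by downward induction on $k$ that this zero can be found
to within $\delta$ with at most $n^{L-k+1}$ evaluations of $A$.

For $k=L$, use Proposition~\ref{p:base}. By \eqref{e:est}, the squared error is
at most
\begin{equation}
2^{13}\rho_L^3\beta_L/\mu
=2^{14+L}\rho_L^{8/3}\rho_L^{1/3}\beta/\mu\leq2^{-20}\rho_L^{8/3}=\delta^2.
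\end{equation}
For $k<L$, use Proposition~\ref{p:step} with $R=\rho_k$ and $b=\beta_k$, so
that $\rho=\rho_{k+1}$ and $\delta\leq2^{-10}R^2$. Since
$2R/s=512R^{-1/2}\leq\rho_L^{-2}$, there are at most $n$ proposals. For each of
them, $B(c_t;4\rho_{k+1})\subset B(o;4\rho_k)$, and on this ball $K_{c_t}+A$ is
bounded by $2\beta_k=\beta_{k+1}$. By Proposition~\ref{p:1}\ref{p:1i},
$(c_t,K_{c_t}+A)$ is therefore an instance of level $k+1$, whose zero is
$J_A^Kc_t$. An evaluation of $K_{c_t}+A$ requires one evaluation of $A$. The
induction hypothesis thus supplies $q_t$ with at most $n^{L-k}$ evaluations of
$A$, which completes the induction.

Finally, apply Proposition~\ref{p:out} with $\rho=\rho_0=2^{-12}$. This is
legitimate because \eqref{e:est} and $\mu r\leq\beta$ give
$\delta\leq2^{-34}\eps/r\leq\eps\rho_0^2/(96r)$. For $x\in B(x_0;2r)$ and
$K=K[\rho_0,\beta]$, the pair $(x,K_x+M)$ is an instance of level $0$. The
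total number of evaluations of $M$ is thus at most
$(2^{29}\zeta^2+1)n^{L+1}\leq Q$.

There are at most $Q/n$ instances of level $L$, each costing $O(n^2N)$
operations. This dominates the ellipsoid updates at the other levels and the
$L+1$ kernel evaluations that accompany each evaluation of $M$. At any time,
the algorithm stores one ellipsoid and one kernel per level, together with at
most $n$ quadratic functions.
\end{proof}

\begin{remark}
The quantity $\zeta$ is intrinsic to the problem. Already in hyperbolic space,
the number of subgradients needed for convex minimization grows at least
linearly in $\zeta$, up to logarithms \cite{Cris23b}; see also \cite{Hami21}.
\end{remark}

On a product of small factors, the recursion can be avoided by letting the
ellipsoid method search over kernels instead of points. The idea of cutting in
a space of polynomials is borrowed from Daskalakis, Farina, and Zhang
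\cite{Dask26}, who use it for $\ell_p$-nonexpansive maps with $p$ even. In the
next theorem, applying the differential of a logarithm also counts as an
operation.

\begin{theorem}\label{t:2}
Let $\YY$ be a symmetric Hadamard manifold of dimension $k$ with curvatures in
$[-1,0]$. Suppose that $\XX=\YY^m$ and take $\kappa=1$. Then Problem~\ref{pb}
can be solved deterministically with $O(\zeta^2m^2\Lambda^{2k+1})$ evaluations
of $M$ and a number of operations polynomial in $\zeta$, $m$, and $\Lambda$.
The constants depend only on $\YY$.
\end{theorem}
\begin{proof}
In normal coordinates at a point of $\YY$, the function
$h\colon(\xi,\eta)\mapsto d(\exp\xi,\exp\eta)^2/2$ is real analytic, with
$\nabla_\xi h(\xi,0)=\xi$ and $\nabla_\xi h(0,\eta)=-\eta$. Apply the Schwarz
lemma in $\eta$ and the Cauchy estimates in $\xi$ to the holomorphic extension
of $\nabla_\xi h-\xi$. We obtain $a\in\left]0,1\right]$ and $C_1\geq1$ such
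that, for $\|\xi\|\leq a$ and $\|\eta\|\leq a$,
\begin{equation}\label{e:ser}
\nabla_\xi h(\xi,\eta)=\xi+\sum_{\alpha\in\mathbb N^k}c_\alpha(\eta)(\xi/a)^\alpha,
\quad c_0(\eta)=-\eta,\quad
\sum_{\alpha\in\mathbb N^k}2^{|\alpha|}\|c_\alpha(\eta)\|\leq C_1\|\eta\|.
\end{equation}
The constants can be chosen independently of the base point and of the
orthonormal basis, since $\YY$ is homogeneous and complex Euclidean balls are
invariant under real orthogonal maps.

Let $n\geq1$ be an integer and set $D=mk\binom{n+k}{k}$. For
$\theta=(\theta_{i,\alpha})_{1\leq i\leq m,\,|\alpha|\leq n}\in\RR^D$, where
$\theta_{i,\alpha}\in\RR^k$, and for $\xi=(\xi_i)_{1\leq i\leq m}\in(\RR^k)^m$,
set
\begin{equation}
S_\theta\xi=\Big(\sum_{|\alpha|\leq n}\theta_{i,\alpha}(\xi_i/a)^\alpha
\Big)_{1\leq i\leq m}\quad\text{and}\quad
P\theta=(-\theta_{i,0})_{1\leq i\leq m}.
\end{equation}
By the Cauchy--Schwarz inequality in each factor, there is $C_2\geq1$,
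depending only on $k$ and $a$, such that $S_\theta$ is bounded by
$C_2\|\theta\|$ and is $C_2\|\theta\|$-Lipschitzian on $B(0;a/2)$. Set
\begin{equation}
\tau=\frac{\min\{a,r\}}{4},\quad\rho=\frac{\tau}{2C_1C_2},\quad R=C_1\rho,\quad
\delta=\frac{\eps\rho^2}{96r},\quad K=K[\rho,\beta].
\end{equation}
Then $r/\rho=O(\zeta)$. By Proposition~\ref{p:out}, it suffices to approximate
$O(\zeta^2)$ points of the form $p=J_M^Ko$, where $o\in B(x_0;2r)$, to within
$\delta$.

Fix such a point $o$, and work in the product normal coordinates at $o$. The
field $A=K_o+M$ is $\mu$-strongly monotone and bounded by $2\beta$ on
$B(o;\tau)$, and $\overline\xi=\log_op$ satisfies $\|\overline\xi\|\leq\rho$.
Set $H=d(\exp_o\cdot,p)^2/2$, which is a sum over the factors, and set
$\overline\theta=(c_\alpha(\overline\xi_i))_{i,\alpha}$, where the coefficients
are those of the $i$th factor. By \eqref{e:ser},
\begin{equation}\label{e:tr}
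\|\overline\theta\|\leq R,\quad P\overline\theta=\overline\xi,\quad\text{and}\quad
\big(\forall\xi\in B(0;\tau)\big)\;\;
\|\xi+S_{\overline\theta}\xi-\nabla H(\xi)\|\leq2^{-n}\tau.
\end{equation}
Now let $\theta\in B(0;2R)$. Since $C_2\|\theta\|\leq\tau\leq1/4$, the operator
$-S_\theta$ maps $B(0;\tau)$ to itself and is $1/2$-Lipschitzian there. Hence
$n$ Picard iterations from $0$ give $\xi\in B(0;\tau)$ such that
$\|\xi+S_\theta\xi\|\leq2^{-n}\tau$. Compute $y=\exp_o\xi$, $u\in Ay$, and
$v=(\mathrm D\log_o)_yu$, so that $\|v\|\leq\|u\|\leq2\beta$. Define
\begin{equation}
\varphi\colon\vartheta\mapsto-\scal{v}{\xi+S_\vartheta\xi}+\mu\|\xi-P\vartheta\|^2
\quad\text{and}\quad e=2^{1-n}\beta\tau.
\end{equation}
Then $\varphi(\theta)\geq-e$. The chain rule, \eqref{e:mono}, and
Lemma~\ref{l:geo}\ref{l:geoi} give
\begin{equation}
\scal{v}{\nabla H(\xi)}=-\scal{u}{\log_yp}\geq\mu\|\xi-\overline\xi\|^2,
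\end{equation}
and \eqref{e:tr} therefore implies that $\varphi(\overline\theta)\leq e$. On
$B(0;2R)$, we have
$\|\nabla\varphi\|\leq2C_2\beta+4\mu\tau\leq4C_2\beta$. Thus
Lemma~\ref{l:loc} applies with $\sigma=\mu$ and $G=4C_2\beta$, for which
$GR/2=\beta\tau\geq e$ and $2RG/e=2^{n+1}$. After $O(D^2n)$ evaluations, it
yields $\widehat\theta$ such that, by Lemma~\ref{l:geo}\ref{l:geoii},
$d(\exp_oP\widehat\theta,p)^2\leq28e/\mu$. Since
$\beta\tau/(\mu\delta^2)=O(\zeta^3\beta/(\mu r\eps^2))$, this is at most
$\delta^2$ for some $n=O(\Lambda)$. Then $D=O(m\Lambda^k)$, and the bounds
follow.
\end{proof}

\section{Applications}\label{sec:5}

In this section, $x_0\in\XX$, $r>0$, $\eps\in\left]0,1\right]$, and
\begin{equation}\label{e:fin}
\zeta=\max\{1,r\sqrt\kappa\},\qquad\Lambda=36+\log_2(\zeta/\eps^2).
\end{equation}
A task is performed \emph{within the stated bounds} if it is performed
deterministically within the bounds of Theorem~\ref{t:1} for these parameters,
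that is, in time $\zeta^2(N\Lambda)^{O(\log\Lambda)}$, and within the
polynomial bounds of Theorem~\ref{t:2} when $\XX=\YY^m$. We first remove the
strong monotonicity assumption.

\begin{corollary}\label{c:1}
Let $M$ be regular, monotone, and bounded by $\beta>0$ on $B(x_0;3r)$, with a
zero $z\in B(x_0;r)$. Then one can find, within the stated bounds, a point $x$
for which there exist $y\in B(x_0;r)$ and $u\in My$ such that
$d(x,y)\leq\eps r$ and $\|u\|\leq\eps\beta$.
\end{corollary}
\begin{proof}
Set $\mu=\eps\beta/r$ and $A\colon y\mapsto My-\mu\log_yx_0$. This field is
regular, $\mu$-strongly monotone, and bounded by $4\beta$ on $B(x_0;3r)$. By
Lemma~\ref{l:zero}\ref{l:zeroii}, it has a zero $y$, and
$u=\mu\log_yx_0\in My$. The monotonicity of $M$ gives
$\scal{\log_yx_0}{\log_yz}\leq0$. Hence \eqref{e:cos} yields
$d(x_0,y)\leq d(x_0,z)\leq r$, and so $\|u\|\leq\eps\beta$. It remains to solve
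Problem~\ref{pb} for $A$, in which case \eqref{e:par} reduces to \eqref{e:fin}.
\end{proof}

Next, we turn to the minimization problem considered in \cite{Cris23}.

\begin{corollary}\label{c:2}
Let $f\colon\XX\to\RR$ be convex and $G$-Lipschitzian on $B(x_0;4r)$, where
$G>0$. Let $C$ be a nonempty closed convex subset of $B(x_0;r)$, for instance
$C=B(x_0;r)$. Suppose that subgradients of $f$ and projections onto $C$ can be
evaluated. Then one can find, within the stated bounds, a point
$\widehat x\in C$ such that $f(\widehat x)\leq\min f(C)+9\eps Gr$.
\end{corollary}
\begin{proof}
Set $F=f+2Gd_C$ and let $z$ minimize $f$ over $C$. On $B(x_0;4r)$, we have
$F\geq f\circ\proj_C\geq f(z)=F(z)$. Thus $z$ is a local, hence global,
minimizer of the convex function $F$. The field $\partial F$ is bounded by $3G$
on $B(x_0;3r)$, and it can be evaluated with one subgradient of $f$ and one
projection. Let $x$, $y$, and $u$ be given by Corollary~\ref{c:1} for
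$M=\partial F$, and set $\widehat x=\proj_Cx$. Then
\begin{equation}
f(\widehat x)\leq F(x)\leq F(y)+3\eps Gr
\leq F(z)+\|u\|\,d(y,z)+3\eps Gr\leq f(z)+9\eps Gr.\qedhere
\end{equation}
\end{proof}

Our last application is a problem with no underlying objective function.

\begin{corollary}\label{c:3}
Let $T\colon\XX\to\XX$ be nonexpansive, with a fixed point $z\in B(x_0;r)$.
Then one can find, within the stated bounds, a point $x$ such that
$d(x,Tx)\leq10\eps r$.
\end{corollary}
\begin{proof}
The field $M\colon y\mapsto-\log_yTy$ is continuous, vanishes at $z$, and is
monotone \cite{Neme99}. On $B(x_0;3r)$, we have
$\|My\|=d(y,Ty)\leq2d(y,z)\leq8r$. Corollary~\ref{c:1} with $\beta=8r$ gives
$d(x,Tx)\leq d(y,Ty)+2d(x,y)\leq10\eps r$.
\end{proof}

\begin{remark}
For positive definite matrices of order $n$, we have $N=n(n+1)/2$ and may take
$\kappa=1$. Corollaries~\ref{c:1}--\ref{c:3} then give quasi-polynomial bounds
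as $n$ grows, and polynomial bounds for $m$-tuples of matrices of fixed order.
We do not know whether a polynomial bound holds as $n$ grows. All our bounds
concern exact real arithmetic; bit complexity is not addressed.
\end{remark}

\end{document}
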